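\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Lagrangian volume minimizers without tangent cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that singularities of Lagrangian volume minimizers need not be modeled on cones. For every sufficiently large $n$ we construct a Lagrangian submanifold of $\C^n$ with one singular point, which is the unique minimizer of volume among Lagrangian currents with the same boundary in each ball about that point. Its volume ratio is a nonconstant periodic function of the logarithm of the radius. Hence the density does not exist and no blow-up is a cone. The Legendrian lift has the same properties in the Heisenberg group. In particular, the monotonicity formula of Schoen and Wolfson has no analogue in high dimensions, even for minimizers.
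\end{abstract}
\maketitle

\section{Introduction}

In this paper, we study the singularities of Lagrangian submanifolds which minimize volume among Lagrangians. Chen and Warren \cite{CW} proved that a $C^1$ Hamiltonian stationary Lagrangian submanifold of $\C^n$ is real analytic, which raises the question of what happens at the points where $C^1$ regularity fails. For minimal submanifolds, the monotonicity formula provides a density and a tangent cone at every point, and the theory of singularities starts from there. We show that for Lagrangian minimizers in high dimensions neither of these has to exist.

We first describe the variational problem. Let $\C^n$ carry its Euclidean metric, its standard symplectic form, and the form $\Omega=dz_1\wedge\dots\wedge dz_n$. On an oriented Lagrangian submanifold $L$ we have $\Omega|_L=e^{i\theta}\vol_L$, where the phase $\theta$ is defined modulo $2\pi$. The submanifold is \emph{Hamiltonian stationary}, that is, critical for volume under compactly supported Hamiltonian deformations, exactly when
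\begin{equation}\label{HS}
\Delta_L\theta=0,
\end{equation}
see \cite{Oh}. By a \emph{Lagrangian current} we mean a compactly supported rectifiable $n$-current of finite mass, with real multiplicities allowed, whose tangent planes are Lagrangian almost everywhere. Let $B_r$ be the ball of radius $r$ about the origin. Suppose that $L$ is properly embedded in $\C^n\setminus\{0\}$ and meets each sphere $\partial B_r$ transversally. We call $L$ \emph{uniquely minimizing} if, for every $r>0$, the current of integration over $L\cap B_r$ has boundary $L\cap\partial B_r$, and every other Lagrangian current with this boundary has strictly larger mass. The competitors may have any topology and need not be exact. They include the images of $L\cap B_r$ under Hamiltonian isotopies supported in $B_r$.

Schoen and Wolfson \cite{SW} proposed minimizing volume among Lagrangians as a way to construct special Lagrangian and minimal Lagrangian submanifolds. In dimension two they found a monotonicity formula for the Legendrian lift, and deduced that minimizing maps are branched immersions away from isolated conical points. The formula was simplified by Rivi\`ere \cite{R}, and the regularity theory was extended to parametrized stationary surfaces by Pigati and Rivi\`ere \cite{PR}. Gaia, Li and Orriols \cite{GLO} showed recently that all the stable Schoen--Wolfson cones minimize among disks.

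In higher dimensions, Orriols \cite{Or} proved that Legendrian minimizers exist and are smooth on a dense open subset of their support. Almost monotonicity formulas are known when the phase is single valued and weakly harmonic. This was proved for Lipschitz gradient graphs by Bhattacharya, Orriols and Skorobogatova \cite{BOS}, who obtained the sharp bound $n-5$ for the dimension of the singular set, and for currents with bounded phase by Ding \cite{D}. Without a condition on the phase, monotonicity fails for exact Hamiltonian stationary submanifolds \cite[Appendix B]{Or}. That leaves open the local structure of minimizers. The lack of a tangent cone analysis is singled out in \cite{BOS} as the obstacle to a general theory, and the question of whether singularities in higher dimensions are modeled on cones is raised in the introduction of \cite{GLO}.

Our main result answers this question in high dimensions.

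\begin{thm}\label{T1}
There is an $n_0$ such that for every $n\ge n_0$ there is a real analytic, exact Lagrangian submanifold $L$, properly embedded in $\C^n\setminus\{0\}$ and diffeomorphic to $\R\times S^1\times S^{n-2}$, with the following properties.
\begin{enumerate}
\item $L$ is uniquely minimizing.
\item $e^{s_0}L=L$ for some $s_0>0$.
\item The ratio $r^{-n}\vol(L\cap B_r)$ is a nonconstant periodic function of $\log r$.
\end{enumerate}
In particular,
\[
0<\liminf_{r\to0}\frac{\vol(L\cap B_r)}{r^n}<\limsup_{r\to0}\frac{\vol(L\cap B_r)}{r^n}<\infty,
\]
and no blow-up of $L$ at the origin is a cone.
\end{thm}

The formula of Schoen and Wolfson holds in the Heisenberg group rather than in $\C^2$. Passing to the lift does not restore it here.

\begin{cor}\label{C1}
The Legendrian lift of $L$ to the Heisenberg group $\mathbb H^n$ minimizes mass among Legendrian currents. At the origin it has no density with respect to Kor\'anyi balls, and none of its blow-ups is invariant under the Heisenberg dilations.
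\end{cor}

We make several remarks. First, the boundary $L\cap\partial B_1$ is smooth, connected and embedded, so Theorem \ref{T1} describes the only solution of a Lagrangian Plateau problem with smooth data. Next, the theorem excludes any inequality for minimizers of the form
\[
r^{-n}\vol(L\cap B_r)\le(1+o(1))R^{-n}\vol(L\cap B_R)+o(1),\qquad r<R\to0,
\]
since such an inequality would force the density to exist. Our examples have nonzero Maslov class, so they are consistent with \cite{BOS} and \cite{D}. Finally, we do not compute $n_0$, and we do not decide what happens for $3\le n<n_0$.

The minimizing property comes from a general criterion. Write $n=N+1$ and $\eps=1/N$. Let $q$ be an odd positive integer and $c=N/q$. Given a function $f(s,\alpha)$ on $\R^2$ such that $f-c\alpha$ is $2\pi$-periodic in $\alpha$ and $f_\alpha>0$, put
\begin{equation}\label{ansatz}
\gamma=e^{s-i\eps(f+f_s/2)},\qquad w=\sqrt{\eps f_\alpha}\,e^{s+i\alpha},
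\end{equation}
and
\[
L_f=\{(\gamma\xi,w):\ s\in\R,\ \alpha\in\R/2\pi q\Z,\ \xi\in S^{N-1}\}\subset\C^N\times\C .
\]

\begin{thm}\label{T2}
There is an absolute constant $c_*$ with the following property. For every $C_0$ there is an $N_0$ such that if $N\ge N_0$,
\begin{equation}\label{hyp}
c_*\le c\le C_0,\qquad \|f-c\alpha\|_{C^{10}(\R^2)}\le C_0,\qquad f_\alpha\ge 1/C_0,
\end{equation}
and $L_f$ is Hamiltonian stationary, then $L_f$ is embedded and uniquely minimizing.
\end{thm}

The choice $f=c\alpha$ gives cones with nonzero Maslov class which minimize with every multiplicity. In dimension two, by contrast, the multiple covers of the nonflat Schoen--Wolfson cones are unstable \cite{SW}.

Our strategy is as follows. At unit distance from the origin, $L_f$ has curvature of order $\sqrt N$, while its volume element changes by a definite factor over radial distances of order $1/N$. This lets us build a calibration supported in a tube of width of order $1/N$, in which $L_f$ is almost flat. Cutting off a calibration near a cone of high dimension is an idea of Lawlor \cite{La}. Here $L_f$ is not minimal, and the calibration inequality holds only on Lagrangian planes. The mean curvature is absorbed by a Lagrange multiplier built from the conjugate function of $\theta$. For surfaces, this conjugate function is used in \cite{GOR} and \cite{GLO}.

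It then remains to find a solution of \eqref{HS} which is periodic in $s$. As $N\to\infty$ the equation becomes parabolic, with $-s$ as time, in the spirit of Perelman's large dimension limit \cite[\S6]{Pe}. The cones $f=c\alpha$, which are twisted products of the kind studied in \cite{CLU}, undergo a Hopf bifurcation near $c=j^2$. We follow the bifurcating branch by the method of \cite{CR}, uniformly in $N$, until $c$ reaches a value $N/q$ at which the submanifold closes up.

The paper is organized as follows. In Section 2 we derive the equation for $f$. In Section 3 we describe the calibrations, and in Section 4 we prove Theorem \ref{T2}. In Section 5 we construct the periodic solutions. Theorem \ref{T1} and Corollary \ref{C1} are proved in Section 6.

\section{Derivation of the reduced equation}

Increasing $\alpha$ by $2\pi$ in \eqref{ansatz} fixes $w$ and multiplies $\gamma$ by $e^{-2\pi i/q}$. So $(\gamma,w)$ is a map from the cylinder $S=\R\times(\R/2\pi q\Z)$ to $\C^*\times\C$. We orient $S$ by $ds\wedge d\alpha$. Set
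\[
a=f_\alpha,\quad \Phi=-f-\frac{f_s}2,\quad P=1+\frac{a_s}{2a},\quad Z=\frac{a_\alpha}{2a},\quad u=\eps\Phi_s,\quad H=\eps aP^2,
\]
and
\begin{gather*}
E=1+u^2+H,\qquad F=aP(Z-u),\qquad G=a(1+Z^2+H),\\
\mathcal D=(Z-u)+i(1+uZ+H),\qquad D=\sqrt a\,|\mathcal D|.
\end{gather*}
Note that $\mathcal D$ is never a nonpositive multiple of $i$. We take $\arg\mathcal D\in(-\pi/2,3\pi/2)$.

\begin{prop}\label{red}
$L_f$ is an exact immersed Lagrangian. Its volume form is $\sqrt\eps\,e^{ns}D\,ds\,d\alpha\,d\xi$ and, with a suitable orientation, its phase is
\[
\theta=\Phi+\alpha+\arg\mathcal D .
\]
It is Hamiltonian stationary if and only if
\begin{equation}\label{eq}
\mathcal H_\eps:=(1-\eps+\eps\partial_s)J_1+\partial_\alpha J_2=0,
\end{equation}
where
\[
J_1=\frac{G\theta_s-F\theta_\alpha}{D},\qquad J_2=\frac{E\theta_\alpha-\eps F\theta_s}{D}.
\]
\end{prop}

\begin{proof}
Since $\Phi_\alpha=-aP$, we have
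\[
\gamma_s=(1+iu)\gamma,\quad \gamma_\alpha=-i\eps aP\gamma,\quad w_s=Pw,\quad w_\alpha=(Z+i)w .
\]
Hence $\gamma_sw_\alpha-\gamma_\alpha w_s=\gamma w\mathcal D\neq0$, and the induced metric on $S$ is
\[
e^{2s}(E\,ds^2+2\eps F\,ds\,d\alpha+\eps G\,d\alpha^2).
\]
The Liouville form $\frac12\sum(x_jdy_j-y_jdx_j)$ pulls back, both to $S$ and to $L_f$, as
\begin{equation}\label{beta}
\frac\eps2e^{2s}(d\Phi+a\,d\alpha)=d\beta,\qquad \beta=-\frac\eps4e^{2s}f_s .
\end{equation}
So both are exact Lagrangians. In particular, the area form of $S$ is $dA=|\gamma w\mathcal D|\,ds\,d\alpha=\sqrt\eps\,e^{2s}D\,ds\,d\alpha$.

The metric of $L_f$ is the sum of the metric of $S$ and $|\gamma|^2g_{S^{N-1}}$. Put
\[
m=|\gamma|^{N-1},\qquad \widetilde\Omega=\gamma^{N-1}d\gamma\wedge dw .
\]
Up to orientation, $\Omega$ pulls back to $\widetilde\Omega\wedge d\xi$, and $\widetilde\Omega|_S=e^{i\theta}m\,dA$ with $\theta$ as stated. Thus \eqref{HS} reads $\dv_S(m\nabla\theta)=0$. If $R$ denotes rotation by $\pi/2$ in $TS$, this says that the one-form
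\begin{equation}\label{flux}
m\,d\theta\circ R=e^{(N-1)s}\big(\eps^{-1/2}J_2\,ds-\eps^{1/2}J_1\,d\alpha\big)
\end{equation}
is closed, which is \eqref{eq}.
\end{proof}

Equation \eqref{eq} makes sense for all real $\eps\ge0$ and $c>0$, and we will use it in this generality in Section 5.

\section{Lagrangian calibrations}

Let $Y:\C^n\to\C^n$ be a Lipschitz vector field. At a point of differentiability, define
\[
A_{jk}=\frac{\partial Y^j}{\partial z_k},\qquad B_{jk}=\frac{\partial Y^j}{\partial\bar z_k},\qquad \mu(Y)=|\tr A|+\|B^{\rm sym}\|_1 .
\]
Here $B^{\rm sym}=(B+B^T)/2$, and $\|\cdot\|_1$ is the sum of the singular values. In a unitary frame $e_1,\dots,e_n$ the matrix of $B$ is $(\bar e_j^{\,T}B\bar e_k)$. The quantity $\mu(Y)$ does not depend on the frame, and it is a convex function of $DY$. We write $|\cdot|$ for the Hilbert--Schmidt norm.

\begin{lem}\label{comass}
On every oriented Lagrangian plane, $d\Re(\iota_Y\Omega)\le\mu(Y)\vol$.
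\end{lem}

\begin{proof}
An oriented orthonormal basis $e_1,\dots,e_n$ of the plane is a unitary frame. Since $d\iota_Y\Omega$ is the Lie derivative of $\Omega$ along $Y$,
\begin{equation}\label{lie}
\frac{d\iota_Y\Omega(e_1,\dots,e_n)}{\Omega(e_1,\dots,e_n)}=\sum_j\bar e_j^{\,T}D_{e_j}Y=\tr A+\sum_j\bar e_j^{\,T}B^{\rm sym}\bar e_j .
\end{equation}
The denominator has modulus one, and the last sum has modulus at most $\|B^{\rm sym}\|_1$.
\end{proof}

\begin{prop}\label{calib}
Let $L$ be a connected oriented Lagrangian, properly embedded in $\C^n\setminus\{0\}$. Assume that $L$ meets each $\partial B_r$ transversally, in a set of volume $O(r^{n-1})$, and that $L\cap B_r$ has finite volume. Let $\rho:\C^n\setminus\{0\}\to[0,1]$ be continuous with zero set $L$. Suppose that there is a Lipschitz vector field $Y$ on $\C^n$ such that
\[
\mu(Y)\le1-\rho^2/4\quad\text{a.e.},\qquad d\big(\Re(\iota_Y\Omega)|_L\big)=\vol_L .
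\]
Then $L$ is uniquely minimizing.
\end{prop}

\begin{proof}
Let $T_0$ be the current of integration over $L\cap B_r$. By Stokes' theorem and the bound on small spheres, $\partial T_0=L\cap\partial B_r$ and $\partial T_0(\Re\iota_Y\Omega)=\vol(L\cap B_r)$. Let $T$ be a Lagrangian current with $\partial T=\partial T_0$. Denote standard mollification by a subscript $\delta$. By convexity, $\mu(Y_\delta)\le(1-\rho^2/4)_\delta$, so Lemma \ref{comass} gives
\[
\partial T_0(\Re\iota_{Y_\delta}\Omega)=T(d\Re\iota_{Y_\delta}\Omega)\le\int(1-\rho^2/4)_\delta\,d\|T\| .
\]
Letting $\delta\to0$ and noting that $\|T\|(\{0\})=0$, we get
\[
\vol(L\cap B_r)\le\int(1-\rho^2/4)\,d\|T\|\le\mathbf M(T).
\]
If equality holds, then $T-T_0$ is a compactly supported cycle with support in $L\cup\{0\}$. By the constancy theorem \cite[\S26]{Si} it is a constant multiple of $L$. Since $L$ is unbounded, the constant is zero.
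\end{proof}

We will estimate $\mu(Y)$ using two elementary inequalities.

\begin{lem}\label{matrix}
Let $0<b<1/2$. For $\sigma,d_0\in\C$, $d\in\C^2$ and a complex $2\times2$ matrix $M$,
\begin{gather*}
|1-2b+\sigma|\le1-2b+\Re\sigma+\frac{|\sigma|^2}{2(1-2b)},\\
\left\|\begin{pmatrix}bI+M&d\\ d^T&d_0\end{pmatrix}\right\|_1\le2b+\Re\tr M+\frac{|M|^2+3|d|^2}{b}+|d_0| .
\end{gather*}
\end{lem}

\begin{proof}
The first follows by squaring. For the second, write the matrix as
\[
\frac1b\begin{pmatrix}bI+M\\ d^T\end{pmatrix}\begin{pmatrix}bI&d\end{pmatrix}+\begin{pmatrix}0&-Md/b\\0&d_0-d^Td/b\end{pmatrix}.
\]
Since $\|X_1X_2\|_1\le(|X_1|^2+|X_2|^2)/2$, the first term has norm at most $2b+\Re\tr M+|M|^2/(2b)+|d|^2/b$. The second has norm at most $|M||d|/b+|d|^2/b+|d_0|$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

Let $K$ be a large absolute constant, to be fixed at the end of the proof, and put
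\[
b=K^{-3/2},\qquad c_*=3K .
\]
In this section $C$ denotes absolute constants. The symbols $O(\cdot)$ and $o(1)$ refer to $N\to\infty$ with $K$ and $C_0$ fixed. They are uniform over all $f$ satisfying \eqref{hyp} and over all points under consideration.

Dilating $L_f$ translates $f$ in $s$, which preserves \eqref{hyp}. All our constructions commute with dilations. So when we work near a point $p\in S$, we may assume that
\[
\ell(p):=|\gamma(p)|/N=1 .
\]

\subsection{The geometry at scale $\ell$}

Write $\dv_m=m^{-1}\dv_S(m\,\cdot)$. Define a vector field $U$ and a function $\lambda$ on $S$ by
\[
U=\Big(\int_0^\infty e^{-n\tau}\frac{D(s-\tau,\alpha)}{D(s,\alpha)}\,d\tau\Big)\partial_s,\qquad
\lambda=\sqrt N\int_0^\infty e^{-(N-1)\tau}J_2(s-\tau,\alpha)\,d\tau .
\]
Then
\begin{equation}\label{Ulambda}
\dv_mU=1,\qquad d(m\lambda)=m\,d\theta\circ R .
\end{equation}
The first identity follows from the formula for the volume form. For the second, note that $m\lambda$ is the integral of the form \eqref{flux} along the line $\alpha=\text{const}$ from $s=-\infty$. That form is closed by \eqref{eq} and decays as $s\to-\infty$.

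Let $\ell(p)=1$, and use the coordinates $x_1=N(s-s(p))$ and $x_2=\sqrt N(\alpha-\alpha(p))$. By \eqref{ansatz} and \eqref{hyp}, the following hold in $C^5$ on bounded sets of $(x_1,x_2)$:
\begin{equation}\label{flat}
\begin{gathered}
\gamma-\gamma(p)=\frac{\gamma(p)}{N}x_1+o(1),\qquad w-w(p)=\frac{w_\alpha(p)}{\sqrt N}x_2+o(1),\\
\theta-\theta(p)=o(1),\qquad \lambda=o(1),\qquad U=\partial_{x_1}+o(1).
\end{gathered}
\end{equation}
Here $|\gamma(p)|/N=1$, and $|w_\alpha(p)|^2/N=a(1+Z^2)$ is bounded above and below in terms of $C_0$.

\begin{lem}\label{tube}
For large $N$, the map $(p,v)\mapsto p+iv$ is a diffeomorphism from $\{v\in T_pS:|v|<2K\ell(p)\}$ onto an open set $\mathcal U\subset\C^*\times\C$. Moreover, $\mathcal U$ is disjoint from its image under $(\gamma,w)\mapsto(-\gamma,w)$.
\end{lem}

\begin{proof}
By \eqref{flat}, the map is a diffeomorphism over each bounded $x$-patch. Suppose that $p+iv$ and $p'+iv'$ agree, possibly after changing the sign of $\gamma$, and that $\ell(p)=1$. Then $|\gamma(p)\mp\gamma(p')|\le5K$ and $|w(p)-w(p')|\le5K$. The first bound gives $s'-s=O(N^{-1})$. Since $|w(p)|=\sqrt{Na}$, the second gives $\alpha'-\alpha=2\pi k+O(N^{-1/2})$ for an integer $k$. Therefore
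\[
\arg\gamma(p')-\arg\gamma(p)=-2\pi k/q+O(N^{-3/2}).
\]
As $q$ is odd, $2\pi k/q$ is at distance at least $\pi/q=\pi c/N$ from $\pi\Z$ unless $q$ divides $k$. In that case we would have $|\gamma(p)\mp\gamma(p')|\ge2c-o(1)>5K$. Hence $q$ divides $k$, the sign was not changed, and $p'$ lies in a bounded $x$-patch about $p$. Thus $(p',v')=(p,v)$.
\end{proof}

It follows that $L_f$ is properly embedded in $\C^n\setminus\{0\}$. The squared distance to the origin on $L_f$ is $e^{2s}(1+\eps a)$, which has positive $s$-derivative for large $N$. So $L_f$ meets all spheres transversally and satisfies the volume bounds in Proposition \ref{calib}.

\subsection{A vector field near $S$}

We regard tangent vectors of $S$ as elements of $\C^2$, so that $T_pS\otimes\C=\C^2$. Let $y_0=e^{-i\theta}U$, and define $y=(y^\gamma,y^w):\mathcal U\to\C^2$ by
\begin{equation}\label{y}
y(p+iv)=y_0(p)+iD_vy_0+e^{-i\theta(p)}\big(\lambda(p)Rv-2ibv\big).
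\end{equation}
Fix $p$, and let $e_1,e_2$ be the oriented orthonormal basis of $T_pS$ with $e_1$ in the direction of $\partial_s$. Let $B_p(y)$ be the matrix of the antiholomorphic derivative of $y$ in this frame, and set
\[
\mathcal T(y)=\partial_\gamma y^\gamma+\partial_wy^w+(N-1)\frac{y^\gamma}{\gamma},\qquad Q_p(y)=\mathcal T(y)+\tr B_p(y).
\]
As in \eqref{lie}, at any point of $\mathcal U$ we have
\begin{equation}\label{Q}
Q_p(y)=\sum_j\bar e_j^{\,T}D_{e_j}y+(N-1)\frac{y^\gamma}\gamma=\frac{d\iota_y\widetilde\Omega(e_1,e_2)}{\widetilde\Omega(e_1,e_2)} .
\end{equation}

The next lemma is where the Hamiltonian stationary equation enters, through \eqref{Ulambda}.

\begin{lem}\label{first}
At the point $p$ we have $e^{i\theta}B_p^{\rm sym}(y)=bI$, $e^{i\theta}Q_p(y)=1$ and $e^{i\theta}\mathcal T(y)=1-2b$. Moreover, the function
\[
v\mapsto\Re\big(e^{i\theta(p)}Q_p(y)(p+iv)\big)
\]
has a critical point at $v=0$.
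\end{lem}

\begin{proof}
For $e\in T_pS$, formula \eqref{y} gives
\[
\tfrac12(D_ey+iD_{ie}y)=e^{-i\theta}\big(be+\tfrac i2\lambda\,R(e)\big).
\]
Since $R$ is antisymmetric, this proves the first claim.

Given $v\in T_pS$, extend it to a tangent field $V$ with $\nabla V(p)=0$, and let $\Psi_t=\mathrm{id}+itV:S\to\C^2$. At $p$ the derivative of $V$ in $\C^2$ is normal, so the tangent plane of $\Psi_t$ at $p$ is $T_pS$ for small $t$. Extend $d\Psi_t$ complex linearly, and define complex tangent fields $\Xi_t$ by $y\circ\Psi_t=d\Psi_t(\Xi_t)$. Let $\dv_t$ be the divergence with respect to the complex two-form $\Psi_t^*\widetilde\Omega$. Then \eqref{Q} says that
\[
Q_p(y)(p+itv)=(\dv_t\Xi_t)(p).
\]
Since $\widetilde\Omega|_S=e^{i\theta}m\,dA$, we have $\dv_0(e^{-i\theta}\Xi)=e^{-i\theta}\dv_m\Xi$ for every $\Xi$. In particular $\dv_0y_0=e^{-i\theta}$, which gives the values of $Q_p$ and $\mathcal T$ at $p$.

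By Cartan's formula and \eqref{y},
\begin{align*}
\Psi_t^*\widetilde\Omega&=(1+it\dv_0V)\,\widetilde\Omega|_S+O(t^2),\\
\Xi_t&=y_0+t\big(i[V,y_0]+e^{-i\theta}(\lambda RV-2ibV)\big)+O(t^2).
\end{align*}
Using $\dv_0[V,y_0]=V(\dv_0y_0)-y_0(\dv_0V)$, we obtain
\begin{align*}
\frac d{dt}\Big|_{t=0}\dv_t\Xi_t&=i\,y_0(\dv_0V)+i\dv_0[V,y_0]+e^{-i\theta}\dv_m(\lambda RV-2ibV)\\
&=e^{-i\theta}\big(d\theta(V)+\dv_m(\lambda RV)-2ib\dv_mV\big).
\end{align*}
At $p$ we have $\nabla V=0$, so \eqref{Ulambda} yields
\[
\dv_m(\lambda RV)=m^{-1}d(m\lambda)(RV)=-d\theta(V).
\]
The expression in parentheses is therefore purely imaginary.
\end{proof}

Now let $\ell(p)=1$, and use unitary coordinates $(z_1,z_2)$ centered at $p$ with axes $e_1,e_2$. By \eqref{flat}, on the part of $\mathcal U$ over a bounded patch, $(N-1)d\gamma/\gamma=dz_1+o(1)$ and
\[
e^{i\theta(p)}y=(1,0)-2ib\,(\Im z_1,\Im z_2)+o(1)
\]
in $C^3$. For this limiting field, $\mathcal T=1-2b-2ib\Im z_1$ and $B=bI$, so $\Re Q\equiv1$. Combining the $C^3$ convergence with Lemma \ref{first} and Taylor's theorem, we find that at $p+iv$ with $|v|\le K$,
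\begin{equation}\label{est}
\begin{aligned}
\Re\big(e^{i\theta(p)}Q_p(y)\big)&=1+o(1)|v|^2,\\
e^{i\theta(p)}\mathcal T(y)&=1-2b-2ibv_1+o(1)|v|,\\
e^{i\theta(p)}B_p^{\rm sym}(y)&=bI+o(1)|v| .
\end{aligned}
\end{equation}
Also $|y|+|Dy|\le C$ there, because $bK\le1$.

\subsection{The calibration}

Consider the points $(z,w)\in\C^N\times\C$ for which $z\cdot z=\sum z_j^2$ has a square root $\gamma$ with $(\gamma,w)\in\mathcal U$. By Lemma \ref{tube} this root is unique. Write
\[
(\gamma,w)=p+iv,\qquad \zeta=z/\gamma=\xi+i\eta,\qquad \xi,\eta\in\R^N .
\]
Since $\zeta\cdot\zeta=1$, we have $\xi\perp\eta$ and $|\xi|^2=1+|\eta|^2$. Define
\[
\rho^2=\min\Big\{1,\ \frac{|v|^2/\ell(p)^2+N^2|\eta|^2}{K^2}\Big\},\qquad g=1-\rho^2,\qquad Y=g\,(y^\gamma\zeta,\ y^w).
\]
At all other points put $\rho=1$ and $Y=0$. Away from the origin, the closure of $\{\rho<1\}$ lies in the open set on which $\gamma$ was defined. So $\rho$ is continuous there, and its zero set is $L_f$. The bounds on $y$ show that $DY$ is bounded and that $Y\to0$ at the origin. Hence $Y$ is Lipschitz.

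On $L_f$ we have $Y=e^{-i\theta}U$, so $\iota_Y\Omega|_{L_f}=\iota_U\vol$. By \eqref{Ulambda}, the exterior derivative of this form is the volume form. By Proposition \ref{calib}, it remains to prove that
\begin{equation}\label{goal}
\mu(Y)\le1-\rho^2/4
\end{equation}
at points with $\rho<1$, $\eta\ne0$ and $\ell(p)=1$. At such a point, $|v|\le K\rho$ and $|\eta|\le K\rho/N$.

We have
\[
\frac{\partial\gamma}{\partial z_k}=\zeta_k,\qquad \frac{\partial\zeta_j}{\partial z_k}=\frac{\delta_{jk}-\zeta_j\zeta_k}{\gamma},\qquad \frac{\partial|\eta|^2}{\partial\bar z}=\frac{i\eta-|\eta|^2\bar\zeta}{\bar\gamma},\qquad \zeta\cdot\frac{\partial|\eta|^2}{\partial z}=0 .
\]
Regard $gy$ as a vector field in $(\gamma,w)$ with $\eta$ frozen, and let $B'$ be its antiholomorphic derivative in these coordinates. Let $\mathbf Z$ be the $n\times2$ matrix with columns $(\zeta,0)$ and $(0,1)$. Then the matrices $A$ and $B$ of $Y$ satisfy
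\begin{equation}\label{AB}
\tr A=\mathcal T(gy),\qquad B=\mathbf ZB'\bar{\mathbf Z}^T-\frac{N^2}{K^2\bar\gamma}\,(\mathbf Zy)\,(i\eta-|\eta|^2\bar\zeta,\ 0)^T .
\end{equation}
Thus $B$ lives on the three dimensional space spanned by $(\xi,0)$, $(0,1)$ and $(\eta,0)$. This is what makes the estimate independent of the dimension. On that space we use the unitary frame
\[
(e_1^\gamma\xi/|\xi|,\ e_1^w),\qquad (e_2^\gamma\xi/|\xi|,\ e_2^w),\qquad (\eta/|\eta|,\ 0),
\]
and write
\[
e^{i\theta(p)}\tr A=1-2b+\sigma,\qquad e^{i\theta(p)}B^{\rm sym}=\begin{pmatrix}bI+M&d\\ d^T&d_0\end{pmatrix}.
\]

At $p+iv$ the gradient of $|v|^2$ is $2iv$, which is orthogonal to $T_pS$, and the gradient of $\ell(p)$ is $O(1/N)$. So with $\eta$ frozen,
\begin{equation}\label{dg}
|Dg|\le C\rho/K,\qquad D_{e_j}g=o(1)\rho^2 .
\end{equation}
In particular $|B'|\le C$. Since $|\gamma|=N+O(1)$ and $|\xi|=1+O(|\eta|^2)$, formula \eqref{AB} gives
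\[
bI+M=e^{i\theta(p)}B_p^{\rm sym}(gy)+o(1)\rho^2,\qquad |d|\le C\rho/K,\qquad d_0=o(1)\rho^2 .
\]
By \eqref{Q}, \eqref{est} and \eqref{dg},
\[
1+\Re\sigma+\Re\tr M=\Re\big(e^{i\theta(p)}Q_p(gy)\big)+o(1)\rho^2=1-\rho^2+o(1)\rho^2 .
\]
Again by \eqref{est} and \eqref{dg},
\begin{gather*}
|\sigma|\le\rho^2+(2bK+C/K+o(1))\rho\le(1+CK^{-1/2})\rho,\\
|M|\le2b\rho^2+(C/K+o(1))\rho\le C\rho/K .
\end{gather*}
Lemma \ref{matrix} now yields
\[
\mu(Y)\le1-\rho^2+\frac{(1+CK^{-1/2})^2}{2(1-2b)}\rho^2+\frac{C}{bK^2}\rho^2+o(1)\rho^2
\le1-\Big(\frac12-CK^{-1/2}-o(1)\Big)\rho^2 .
\]
We fix $K$ so that $CK^{-1/2}\le1/8$, and then take $N$ large. This proves \eqref{goal} and Theorem \ref{T2}. \qed

\section{Periodic solutions}

Fix an integer $j\ge2$. We look for solutions of \eqref{eq} of the form
\begin{equation}\label{per}
f=c\alpha+\frac2j\,h(\varphi_1,\varphi_2),\qquad \varphi_1=\nu s,\quad\varphi_2=j\alpha,
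\end{equation}
where $h$ is $2\pi$-periodic in both variables and odd in $\varphi_2$. The real numbers $c$ and $\nu$ are among the unknowns. Let $h_1=\cos\varphi_1\sin\varphi_2$.

\begin{prop}\label{hopf}
For every sufficiently large $j$ there are $t_0,\eps_0>0$ with the following property. For each $\eps\in[0,\eps_0]$, equation \eqref{eq} has a family of solutions $(h,c,\nu)$ of the form \eqref{per}, depending continuously on $t\in[-t_0,t_0]$, with $\nu\in[j/2,2j]$ and
\[
h=th_1+O(t^2)\ \text{ in }C^{10},\qquad c=c_0(\eps)+c_2(\eps)t^2+O(t^3).
\]
The errors are uniform in $\eps$. Moreover $c_2(\eps)\ge j^2/24$, and $c_0(\eps)\to j^2$ as $\eps\to0$.
\end{prop}

The proof occupies this section. In the first two subsections, constants may depend on $j$ but not on $\eps$.

\subsection{Function spaces and the linearization}

For $(l,k)\in\Z^2$ let $W=1+|l|+\eps l^2+k^2$. For $r\ge0$ let $\mathcal A^r$ be the space of periodic functions with finite norm
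\[
\sum_{l,k}|\hat h(l,k)|\,(1+|l|+|k|)^{10}\,W^r .
\]
Since $W(l+l',k+k')\le4W(l,k)W(l',k')$, multiplication is bounded on $\mathcal A^r$, uniformly in $\eps$. The operators $\partial_\alpha$ and $\sqrt\eps\,\partial_s$ lower $r$ by $1/2$, and $\partial_s$ lowers it by $1$, again with uniform bounds.

Let $h$ be small in $\mathcal A^2$. Then $a$, $Z$, $u$ and $\sqrt\eps P$ lie in $\mathcal A^1$, and $P\in\mathcal A^{1/2}$. Expanding in power series about $h=0$, we see that $E$, $G$, $1/D$, $\sqrt\eps F$ and $\theta-(1-c)\alpha$ lie in $\mathcal A^1$, while $F\in\mathcal A^{1/2}$. It follows that $J_1\in\mathcal A^0$, and that $\sqrt\eps J_1$ and $J_2$ lie in $\mathcal A^{1/2}$. Therefore
\[
\mathcal H_\eps=(1-\eps)J_1+\sqrt\eps\,\partial_s(\sqrt\eps J_1)+\partial_\alpha J_2
\]
is an analytic function of $(h,c,\nu)$ with values in $\mathcal A^0$. It is defined and bounded on a ball about $h=0$, with radius and bound independent of $\eps$, for $(c,\nu)$ near any given pair of positive numbers. It vanishes at $h=0$. It is odd in $\varphi_2$ when $h$ is, because $a,P,E,G,D$ are then even and $Z,u,F,\theta-\pi/2$ are odd. From now on we use only odd functions, so that $k\ne0$.

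At $h=0$ we have $\theta_\alpha=1-c$, $F=\theta_s=0$, and
\[
E=\kappa,\qquad G=c\kappa,\qquad D=\sqrt c\,\kappa,\qquad\text{where }\kappa=1+\eps c .
\]
Vary $f$ in the direction $e^{ps+ijk\alpha}$, where $p=il\nu$, and put $X=j^2k^2/c$. Omitting the exponential, the first variations are
\[
\dot\theta=-\frac{M_2}2,\qquad \dot F=-\frac c2\big(X-\eps p(p+2)\big),\qquad (E/D)^{\boldsymbol\cdot}=-\frac{ijk}{2c^{3/2}},
\]
where we write
\[
M_1=p(1-\eps+\eps p)-X,\qquad M_2=p+2+\frac{\eps p(p+2)-X}{\kappa}.
\]
So the linearization of $\mathcal H_\eps$ in $h$ is $-\sqrt c/j$ times the Fourier multiplier
\[
\Lambda_\eps=M_1M_2+(c-1)\Big[\frac{(1-\eps+\eps p)(X-\eps p(p+2))}{\kappa}+\frac Xc\Big].
\]
Since $p$ is imaginary, $|M_1|$ and $|M_2|$ are comparable to $W$ when $W$ is large, while the remaining term is $O(W^{3/2})$. Thus
\begin{equation}\label{high}
|\Lambda_\eps|\ge W^2/C
\end{equation}
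outside a finite set of modes which does not depend on $\eps$.

For $\eps=0$,
\begin{equation}\label{L0}
\Lambda_0=p^2+2p(1-X)+X^2-2X+(c-1/c)X .
\end{equation}
Take $c=j^2$ and $\nu^2=c-1-1/c$. Then $X=k^2$. The imaginary part of $\Lambda_0$ vanishes only if $l=0$ or $k=\pm1$. If $l=0$, then $\Lambda_0>0$. If $k=\pm1$, then $\Lambda_0=(1-l^2)\nu^2$. Hence the kernel consists of the modes $|l|=|k|=1$, and is spanned by $\cos\varphi_1\sin\varphi_2$ and $\sin\varphi_1\sin\varphi_2$. At $l=k=1$ we have
\[
\partial_\nu\Lambda_0=-2\nu,\qquad \Im\partial_c\Lambda_0=2\nu/c .
\]
So $(c,\nu)\mapsto\Lambda_0(1,1)\in\C$ has invertible differential.

For small $\eps$ there is therefore a pair $(c_0(\eps),\nu_0(\eps))$, continuous in $\eps$, at which $\Lambda_\eps(1,1)=0$ and the differential is uniformly invertible. At this pair, \eqref{high} holds for all modes other than $|l|=|k|=1$, after enlarging $C$.

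\subsection{The bifurcating branch}

Write $h=t(h_1+\chi)$, where $\chi\in\mathcal A^2$ has no modes with $|l|=|k|=1$. Consider the equation
\[
t^{-1}\mathcal H_\eps\big(t(h_1+\chi),c,\nu\big)=0 .
\]
The left side is analytic, also at $t=0$, and it vanishes at $t=0$, $\chi=0$, $(c,\nu)=(c_0,\nu_0)$. Its differential in $(\chi,c,\nu)$ at this point is an isomorphism onto the odd functions in $\mathcal A^0$, with uniformly bounded inverse. Indeed, $\chi$ accounts for all modes outside the kernel, and $(c,\nu)$ accounts for the remaining two real dimensions. The implicit function theorem gives an analytic branch of solutions for $|t|\le t_0$. The number $t_0$ and the bounds on the branch are independent of $\eps$.

Write $h=th_1+t^2h_2+\cdots$. The terms of $\mathcal H_\eps$ which are quadratic in $h_1$ contain only modes with $|k|=2$ and $l\in\{0,\pm2\}$. So $c$ and $\nu$ have no terms linear in $t$, and $h_2$ consists of these modes. The coefficient $c_2(\eps)$ is then determined by the modes $|l|=|k|=1$ of the equation at order $t^3$. This computation involves finitely many modes and division by quantities which do not vanish at $\eps=0$. Hence $c_2(\eps)$ is continuous at $\eps=0$. To finish the proof of Proposition \ref{hopf}, it suffices to show that
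\begin{equation}\label{c2}
c_2(0)=j^2\big(\tfrac1{12}+O(1/j)\big)\qquad\text{as }j\to\infty .
\end{equation}

\subsection{The direction of bifurcation}

Let $\eps=0$. Then $E=1$, $D=\sqrt G$ and $\arg\mathcal D=\pi/2-\arctan Z$. Put
\[
\delta=c^{-1/2},\qquad x=\alpha/\delta,\qquad \tau=s/\delta,\qquad f=c\alpha+2\delta\psi .
\]
With $\hat a=1+2\delta^2\psi_x$, we have
\begin{gather*}
Z=\delta\psi_{xx}/\hat a,\qquad P=1+\delta\psi_{x\tau}/\hat a,\qquad \Gamma:=\delta^2G=\hat a(1+Z^2),\\
\theta=(\delta-\delta^{-1})x-\psi_\tau-2\delta\psi-\arctan Z+\pi/2 .
\end{gather*}
After multiplication by $\delta/\sqrt G$, equation \eqref{eq} becomes
\[
\theta_\tau-\frac{PZ}{1+Z^2}\,\theta_x+\delta\,\Gamma^{-1/2}\big(\Gamma^{-1/2}\theta_x\big)_x=0 .
\]
Note that $\Gamma=1+O(\delta^2)$ and $\theta_x=-\delta^{-1}(1+\delta\psi_{x\tau}+O(\delta^2))$. Modulo $O(\delta^2)$, the three terms are therefore
\[
-\psi_{\tau\tau}-2\delta\psi_\tau-\delta\psi_{xx\tau},\qquad \psi_{xx}+2\delta\psi_{xx}\psi_{x\tau},\qquad -\delta\psi_{xx\tau}.
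\]
So the equation has the form
\begin{equation}\label{wave}
\mathcal L\psi-2\delta\,\psi_{xx}\psi_{x\tau}=\delta^2\mathcal N .
\end{equation}
Here $\mathcal N$ is analytic in $\delta$ and in the derivatives of $\psi$, and is at least quadratic in $\psi$. The exact linear part, corresponding to $\delta^2\Lambda_0$ in \eqref{L0}, is
\[
\mathcal L=\partial_\tau^2-\partial_x^2+2\delta\,\partial_\tau(1+\partial_x^2)+\delta^2(\partial_x^4+2\partial_x^2)+\delta^4\partial_x^2 .
\]

In these variables $\varphi_1=\nu\delta\tau$ and $\varphi_2=j\delta x$. At $t=0$ we have $j\delta=1$ and $(\nu\delta)^2=1-\delta^2-\delta^4$. Also $\psi=h/(j\delta)=th_1+t^2h_2+O(t^3)$.

At order $t^2$, equation \eqref{wave} reads
\[
\mathcal Lh_2=\frac\delta2\sin2\varphi_1\sin2\varphi_2+O(\delta^2).
\]
The operator $\mathcal L$ multiplies $\sin2\varphi_2$ by $4+O(\delta^2)$, and multiplies $e^{2i\varphi_1}\sin2\varphi_2$ by $-12i\delta+O(\delta^2)$. Hence
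\[
h_2=\tfrac1{24}\cos2\varphi_1\sin2\varphi_2+O(\delta).
\]

At order $t^3$ we take the coefficient of $\sin\varphi_1\sin\varphi_2$. Write $(j\delta)^2=1+k_2t^2+O(t^3)$. The only part of $\mathcal L$ which contributes is $2\delta\partial_\tau(1+\partial_x^2)$, and it gives $2\delta k_2(1+O(\delta^2))$. Next, up to $O(\delta)$,
\[
h_{1,xx}h_{2,x\tau}+h_{2,xx}h_{1,x\tau}
=\tfrac16\big(\cos\varphi_1\sin2\varphi_1\sin\varphi_2\cos2\varphi_2+\cos2\varphi_1\sin\varphi_1\sin2\varphi_2\cos\varphi_2\big).
\]
The coefficient of $\sin\varphi_1\sin\varphi_2$ here is $\frac16(-\frac14-\frac14)=-\frac1{12}$. Thus \eqref{wave} gives
\[
2\delta k_2+\frac\delta6=O(\delta^2),\qquad\text{so}\qquad k_2=-\frac1{12}+O(\delta).
\]
Since $c=j^2/(j\delta)^2$, we get $c_2(0)=-j^2k_2$. This proves \eqref{c2} and Proposition \ref{hopf}. \qed

\section{Proof of Theorem \ref{T1}}

Fix $j\ge4$ so large that Proposition \ref{hopf} applies and $j^2\ge2c_*$. For the solutions given there, define
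\[
\mathcal M(s)=\frac1{2\pi}\int_0^{2\pi}e^{-a/2}\sqrt{a(1+Z^2)}\,d\alpha .
\]
Writing primes for derivatives in $\varphi_2$, we have $a=c+2h'$ and $Z=jh''/a$. We expand the integrand to second order in $h$. The linear terms have mean zero, and we find
\[
\mathcal M(s)=\sqrt c\,e^{-c/2}\Big[1+\frac{t^2}4\Big(1-\frac2c+\frac{j^2-1}{c^2}\Big)\cos^2\nu s+O(t^3)\Big],
\]
uniformly in $\eps$. Hence we can fix $t_1\in(0,t_0/2)$ so small that, for all small $\eps$ and all $t\in[t_1,2t_1]$,
\begin{equation}\label{osc}
\mathcal M(0)\ge(1+t_1^2/10)\,\mathcal M(\pi/(2\nu)),\qquad c\in[j^2/2,2j^2],\qquad a\ge1 .
\end{equation}
By the lower bound on $c_2(\eps)$, we may also arrange that
\[
c|_{t=2t_1}-c|_{t=t_1}\ge j^2t_1^2/16 .
\]

Now let $\eps=1/N$. The numbers $N/q$ with $q$ odd have gaps of size $O(1/N)$ in $[j^2/2,2j^2]$. So for every large $N$, the intermediate value theorem gives a $t\in[t_1,2t_1]$ and an odd $q$ with $c=N/q$. The corresponding function $f$ solves \eqref{eq} and satisfies \eqref{hyp} with $C_0$ independent of $N$.

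Let $L=L_f$. It is exact and Hamiltonian stationary by Proposition \ref{red}. For large $N$ it is embedded and uniquely minimizing by Theorem \ref{T2}. It is real analytic by \cite[Theorem 1.3]{CW}, which states that every $C^1$ Hamiltonian stationary Lagrangian submanifold of $\C^n$ is real analytic. Since $f$ has period $s_0=2\pi/\nu$ in $s$, we have $e^{s_0}L=L$, and the volume ratio is periodic in $\log r$. We note in passing that $\theta$ changes by $2\pi(q-N)\ne0$ around the circle factor.

It remains to compute the volume ratio. The part of $L$ in $B_r$ is given by $s<s_r(\alpha)$, where $e^{2s_r}(1+\eps a(s_r,\alpha))=r^2$. Thus
\[
s_r=\log r-\frac\eps2\,a(\log r,\alpha)+O(\eps^2).
\]
Also $D=\sqrt{a(1+Z^2)}+O(\eps)$, and $D_s$ is bounded. Therefore
\[
\int_{-\infty}^{s_r}e^{ns}D\,ds=\frac{r^n}n\Big(e^{-a/2}\sqrt{a(1+Z^2)}\,\Big|_{s=\log r}+O(\eps)\Big).
\]
Integrating over $\alpha$ and $\xi$ with the volume form of Proposition \ref{red}, we obtain
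\begin{equation}\label{ratio}
\frac{\vol(L\cap B_r)}{r^n}=\frac{2\pi q\sqrt\eps\,|S^{N-1}|}{n}\big(\mathcal M(\log r)+O(\eps)\big).
\end{equation}
The function $\mathcal M$ is bounded below independently of $N$. By \eqref{osc}, the ratio is not constant when $N$ is large.

Finally, since $e^{s_0}L=L$, every sequence of rescalings $r_i^{-1}L$ has a subsequence converging to $e^{\sigma}L$ for some $\sigma\in[0,s_0]$. The convergence is smooth away from the origin, and holds in the sense of currents and of varifolds. The volume ratio of $e^\sigma L$ is not constant, so $e^\sigma L$ is not a cone. \qed

\subsection{Proof of Corollary \ref{C1}}

We take $\mathbb H^n=\C^n\times\R$, with last coordinate $\varsigma$ and contact form $d\varsigma-\frac12\sum(x_jdy_j-y_jdx_j)$. The horizontal metric is the one for which the projection $\pi:\mathbb H^n\to\C^n$ is isometric on contact planes. The lift $\widehat L$ is the graph over $L$ of the function $\beta$ in \eqref{beta}.

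Let $T$ be a compactly supported rectifiable Legendrian current with the same boundary as $\widehat L\cap\pi^{-1}(B_r)$. Then $\pi_\#T$ is a Lagrangian current with boundary $L\cap\partial B_r$, so
\[
\mathbf M(T)\ge\mathbf M(\pi_\#T)\ge\vol(L\cap B_r)=\mathbf M\big(\widehat L\cap\pi^{-1}(B_r)\big).
\]
Hence $\widehat L$ is minimizing.

The lift is invariant under the Heisenberg dilation with factor $e^{s_0}$. Its blow-ups are therefore the lifts of the submanifolds $e^\sigma L$, and none of these is dilation invariant. On $\widehat L$ we have $\beta=O(\eps)|z|^2$, where $z$ is the coordinate on $\C^n$. So the Kor\'anyi gauge $(|z|^4+16\varsigma^2)^{1/4}$ equals $|z|(1+O(\eps^2))$ there. Since $(1+O(\eps^2))^n=1+O(\eps)$, formula \eqref{ratio} also holds for the mass of $\widehat L$ in Kor\'anyi balls. By \eqref{osc} and periodicity, the density does not exist. \qed

\end{document}
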